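\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,framed,hyperref}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\vol}{vol}

\title[Hyperbolic equilibrium states via geometric measure theory]{Hyperbolic equilibrium states of arbitrary diffeomorphisms via geometric measure theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

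\begin{document}

\begin{abstract}
Climenhaga, Pesin, and Zelerowicz obtained the equilibrium state of a H\"older potential on a uniformly hyperbolic set by pushing forward a Hausdorff-type measure on an unstable leaf. We remove the assumption of uniform hyperbolicity. For any $C^{1+\alpha}$ diffeomorphism we define reference measures using covers at hyperbolic times. Whenever such a measure is nonzero, its averaged pushforwards converge to a hyperbolic equilibrium state. Every ergodic hyperbolic equilibrium state of saddle type arises this way, and its unstable conditional measures are given by an explicit formula. For $C^\infty$ diffeomorphisms with a dimensional pressure gap, we prove that there are finitely many ergodic equilibrium states and, when there is only one, we remove the subexponential error from Yomdin's bound on volume growth. No symbolic dynamics is used in the construction.
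\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Equilibrium states beyond uniform hyperbolicity}
An \emph{equilibrium state} for a diffeomorphism $f$ and a potential $\ph$ is an invariant probability measure that maximizes $h_\mu(f)+\int\ph\,d\mu$. The supremum of this quantity is the \emph{pressure} $P$. For H\"older potentials on a transitive locally maximal hyperbolic set, Climenhaga, Pesin, and Zelerowicz \cite[Theorem 4.11]{CPZ19} built the equilibrium state in the way one builds an SRB measure. They define a \emph{reference measure} on an unstable leaf by imitating Hausdorff measure, with a Bowen ball of order $n$ weighted by $e^{S_n\ph-nP}$. They then push this measure forward and average.

They proposed the method as a tool for systems with weaker hyperbolicity, and Climenhaga \cite{Cli} asked whether it extends to the non-uniformly hyperbolic setting. We show that it does, with no assumption on the dynamics. Informally, our main result is the following.

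\begin{framed}\noindent
\emph{For every $C^{1+\alpha}$ diffeomorphism and every H\"older potential, the limits of the averaged pushforwards of the nonzero reference measures are exactly the ergodic hyperbolic equilibrium states of saddle type.}
\end{framed}

Precise statements appear in \S\ref{sec:results}. Equilibrium states need not exist in this generality, so the result is also a criterion for existence. It cannot be extended to all equilibrium states with zero Lyapunov exponents; see Remark \ref{rmk:sharp}.

\subsection{Reference measures at hyperbolic times}
We make two changes to the definition in \cite{CPZ19}. A ball of order $n$ may only cover points for which $n$ is a hyperbolic time, and a point may be covered fractionally by several balls. For a uniformly hyperbolic set these changes affect the measure by at most a bounded factor.

The proof in \cite{CPZ19} rests on two-sided bounds for partition sums on every leaf, which are not available here. We replace them with one upper bound, Proposition \ref{prop:kraft}, an analogue of Kraft's inequality for prefix codes. It applies to orbit segments of \emph{different} lengths. Applied to an equilibrium state, it forces a certain cocycle to be a coboundary, and it also yields the lower bounds that we need.

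\subsection{Smooth systems}
When $f$ is $C^\infty$, Yomdin's theory lets us control the non-hyperbolic times too. Suppose that the equilibrium states are uniformly separated from having a zero exponent on the stable side, and that discs of dimension less than the unstable dimension do not carry full pressure. We show that there are then finitely many ergodic equilibrium states. If there is only one, the reference measure of every compact smooth disc is finite. One consequence is that for a transitive $C^\infty$ surface diffeomorphism with topological entropy $h>0$, every smooth arc $\gamma$ satisfies
\[
\operatorname{length}(f^n\gamma)\le C_\gamma e^{nh}\quad\text{for all }n\ge0,
\]
and typical unstable arcs satisfy a matching lower bound.

\subsection{Some history}
The construction of \cite{CPZ19} has been extended to partially hyperbolic systems with Lyapunov stable center \cite{CPZ20}, hyperbolic flows \cite{Cli}, and shift spaces \cite{CD1}. For related work on Sinai billiards and on expanding foliations, see \cite{CD2,BSYY}. A different construction, in which the initial density changes with $n$, is studied in \cite{DQ}.

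For general diffeomorphisms, hyperbolic equilibrium states have been studied through the codings of Sarig \cite{Sar} and Ben Ovadia \cite{BO18}. With these, Buzzi, Crovisier, and Sarig \cite{BCS22} proved uniqueness in each homoclinic class. Ben Ovadia \cite{BO23} used them to build invariant families of leaf measures, to describe the conditional measures of equilibrium states, and to characterize existence by a leaf condition. This is the closest earlier work. Local uniqueness and leaf measures with prescribed scaling are therefore not new in themselves. What is new in Theorems \ref{thm:main} and \ref{thm:converse} is the direct Carath\'eodory construction, which works on arbitrary discs, and its exact identification with the conditional measures.

In the smooth case, Yomdin \cite{Yom} bounds volume growth by $e^{nh+o(n)}$; see \cite{Zang} for recent results on the exponential rate for surfaces. Strong positive recurrence was proved for smooth surface diffeomorphisms in \cite{BCS25,LuoY}. Burguet, Liao, and Tong \cite{BLT} proved it in any dimension, together with finiteness of the number of ergodic measures of maximal entropy and several stability results, when $h$ exceeds the second largest growth rate of the exterior powers of $Df$. Our finiteness theorem replaces these derivative growth rates with Buzzi's dimensional entropies \cite{Buz09} and allows a potential. In particular, it covers all of Buzzi's entropy-hyperbolic diffeomorphisms. We know of no earlier bound on volume growth without a subexponential error in this generality.

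We borrow hyperbolic times from \cite{ABV}, shadowing from \cite{Kat}, counting by concatenation from \cite{Bow}, and the three-part decomposition of orbits from \cite{CT}. The thick and thin charts of \S\ref{sec:smooth} are close in spirit to the red and blue charts of \cite{BOB,BLT}.

\subsection{Plan of the paper}
We give background in \S\ref{sec:background} and state the results in \S\ref{sec:results}. The counting estimate is proved in \S\ref{sec:counting}, and the basic properties of the reference measures in \S\ref{sec:measures}. We prove the main theorems in \S\ref{sec:construction} and treat smooth systems in \S\ref{sec:smooth}.

\section{Equilibrium states and hyperbolic times}\label{sec:background}

\subsection{The setting}
Let $f$ be a $C^{1+\alpha}$ diffeomorphism of a closed Riemannian manifold $M$, and let $\ph\colon M\to\mathbb R$ be $\alpha$-H\"older, where $0<\alpha\le1$. Choose $b\ge1$ with $\|Df^{\pm1}\|\le e^b$. Let $\Lambda$ be a locally maximal compact invariant set; the main case is $\Lambda=M$. Invariant measures and the pressure $P$ refer to $f|_\Lambda$. The \emph{weight} of an orbit segment is
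\[
w_n(x)=e^{S_n\ph(x)-nP}.
\]
Let $\ZZ_n(A,\tau)$ be the supremum of $\sum_{x\in E}w_n(x)$ over $(n,\tau)$-separated sets $E\subset A$. Then $\ZZ_n(\Lambda,\tau)\le e^{o(n)}$ for each $\tau>0$. The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Hyperbolic times}
Fix $1\le k<\dim M$. Let $\hat M$ be the bundle of $k$-planes $\hat x=(x,E)$, with a metric for which the projection to $M$ is $1$-Lipschitz. Write $\hat\Lambda$ for the part over $\Lambda$ and $\hat f$ for the induced map. The continuous functions
\[
a_n(\hat x)=\log\max\big\{\|(Df^n|_E)^{-1}\|,\ \|Df^n\colon T_xM/E\to T_{f^nx}M/Df^nE\|\big\}
\]
are subadditive, and $|a_n|\le bn$. Fix $\chi\in(0,1]$ and $\ell\ge1$, and put $\lambda=\chi/4$ and $\eps=\alpha\chi/100$. A segment $(\hat x,n)$ with $\hat x\in\hat\Lambda$ and $n\ge0$ is \emph{good} if
\[
a_{j-i}(\hat f^i\hat x)\le\ell-\chi(j-i)+\eps\min(i,n-i)\qquad(0\le i\le j\le n).
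\]
A compact set $O\subset\hat\Lambda$ is \emph{$\delta$-linked} if for all $\hat x,\hat y\in O$ some good segment starts at distance $<\delta$ from $\hat x$ and ends at distance $<\delta$ from $\hat y$. Length zero is allowed, so every compact set of diameter $<\delta$ is $\delta$-linked.

\begin{definition}
\emph{Data} are a tuple $\C=(\ph,k,\chi,\ell,r,O)$ with $0<r\le r_0(\chi,\ell)$ and with $O$ a $\delta(\chi,\ell,r)$-linked set; the constants $r_0$ and $\delta$ are fixed in \S\ref{sec:counting}. An integer $n\ge0$ is a \emph{hyperbolic time} for $\hat x\in\hat\Lambda$ if $\hat f^n\hat x\in O$ and
\begin{equation}\label{eq:hyp}
a_{j-i}(\hat f^i\hat x)\le\ell-\chi(j-i)+\eps|i-n|\qquad(0\le i\le j<\infty).
\end{equation}
The \emph{block} $\K$ is the compact set of $\hat x\in O$ for which \eqref{eq:hyp} holds with $n=0$ for all integers $i\le j$.
\end{definition}

The segment between two hyperbolic times is good and has its ends in $O$. For any $x\in M$, define the \emph{tube}
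\[
T_n(x,t)=\{y\in M: d(f^jx,f^jy)\le te^{-\lambda\min(j,n-j)}\text{ for }0\le j\le n\}.
\]
Tubes are closed balls for a metric that increases with $n$. Since $\ph$ is H\"older, $w_n$ varies by a bounded factor on any tube with $t\le1$.

\subsection{Hyperbolic measures}\label{sec:hypmeas}
Let $\mu$ be ergodic, with $k$ positive exponents and all other exponents negative. Put $\hat x=(x,E^u(x))$, and let $\hat\mu$ be the corresponding lift. We call $\mu$ \emph{visible} if $\hat\mu(\K)>0$. A point is \emph{typical} if it lies in an invariant set of full measure, which we shrink as needed. We use the following standard facts.

\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} (See \cite{BP}.) For typical $x$, the points whose orbits approach that of $x$ exponentially form an immersed manifold $W^s(x)$. Its points and tangent vectors contract at any rate slower than the weakest stable exponent. If $E$ is transverse to $W^s(x)$ at $z$, then $d(\hat f^n(z,E),\hat f^n\hat x)\to0$. The tangent planes of $W^u(x)$ approach the orbit of $\hat x$ exponentially in backward time, uniformly on compact subsets. We write $B^u(x,t)$ for intrinsic balls in $W^u(x)$.
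\item\label{H2} (See \cite{LS,LY,Bro}.) There is a measurable partition $\xi$ such that $\xi(x)$ is a relatively compact neighborhood of $x$ in $W^u(x)$, the partitions $f^{-n}\xi$ increase to the partition into points, and $H_\mu(f^{-1}\xi\,|\,\xi)=h_\mu(f)$. We write $\mu_x$ for the conditional measure on $\xi(x)$.
\end{enumerate}

Suppose that all exponents exceed $2\chi$ in modulus, and put $\beta=\max(a_N/N+2\chi,0)$. Then $\int\beta\,d\hat\mu\to0$ as $N\to\infty$; this does not need ergodicity. Cutting an orbit into blocks of length $N$ in $N$ ways and averaging gives
\begin{equation}\label{eq:beta}
a_n\le\ell_0-2\chi n+S_n\beta,\qquad \ell_0=4bN.
\end{equation}
If the averages of $\beta$ along the orbit over all intervals $[i,n)$ and $[n,j)$ are at most $\eps$, then $S_{j-i}\beta(\hat f^i\hat x)\le\eps(|i-n|+j-i)$. Hence \eqref{eq:hyp} holds when $\ell\ge\ell_0$.

Let $\Pi$ be the set of points of $\hat\Lambda$ at which all forward and backward averages of $\beta$ are at most $\eps/2$. Then $\Pi\cap O\subset\K$, and the maximal ergodic inequality gives $\hat\mu(\Pi)\ge1-\frac4\eps\int\beta\,d\hat\mu$.

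\begin{definition}
The data $\C$ are \emph{adapted} to $\mu$ if all exponents exceed $2\chi$ in modulus and, for some $N$, we have $\ell\ge\ell_0$ and $\hat\mu(\Pi\cap\Int O)>0$. The interior is taken in $\hat\Lambda$.
\end{definition}

Thus for all small $\chi$, all large $\ell$, and any finite cover of $\hat\Lambda$ by small balls, one of the balls gives adapted data. So a countable list of data, chosen in advance, serves all hyperbolic measures. The gap between $\eps/2$ and $\eps$ has the following consequence.
\begin{enumerate}[label=(H\arabic*),resume]
\item\label{H3} If $\hat z\in\hat\Lambda$ is forward asymptotic to $\hat x$, then every large $n$ for which $\hat f^n\hat x$ lies in a given compact subset of $\Pi\cap\Int O$ is a hyperbolic time for $\hat z$.
\end{enumerate}

\section{Description of reference measures and main results}\label{sec:results}

\subsection{Construction of reference measures}
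Let $W\subset M$ be any injectively immersed $C^1$ manifold of dimension $k$. For $z\in W$ put $\hat z=(z,T_zW)$. Let $d_n^W(y,z)$ be the intrinsic distance between $f^ny$ and $f^nz$ in $f^nW$, and let $B_n^W(y,t)$ be the open balls of this metric.

Let $W_n$ be the closed set of $z\in W\cap\Lambda$ for which $n$ is a hyperbolic time of $\hat z$. Let $W^\theta$ be the set of points whose hyperbolic times have lower density $>\theta$, and let $W^*=\bigcup_{\theta>0}W^\theta$.

\begin{definition}
The \emph{reference measure} of $Z\subset W$ is
\begin{equation}\label{eq:def}
m_W(Z)=\lim_{N\to\infty}\inf\sum_ic_i\,e^{S_{n_i}\ph(y_i)-n_iP}.
\end{equation}
The infimum is over countable families with $c_i\ge0$, $y_i\in W$, and $n_i\ge N$, such that each ball $B_i=B^W_{n_i}(y_i,r)$ has diameter at most $1/N$ in $W$ and
\[
\sum_ic_i\one_{B_i\cap W_{n_i}}\ge\one_{Z\cap W^*}.
\]
\end{definition}

Coefficients $c_i$ of this kind are familiar from weighted Hausdorff measure \cite[2.10.24]{Fed}. The definition refers to no invariant measure.

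\subsection{Statements of main results}

\begin{theorem}\label{thm:finite}
For all data $\C$ and every $W$, $m_W$ is a $\sigma$-finite Borel measure, and $m_{fW}(fZ)=\int_Ze^{P-\ph}\,dm_W$ for every Borel set $Z\subset W$.
\end{theorem}

\begin{theorem}\label{thm:main}
Fix data $\C$ and suppose that $m_W\ne0$ for some $W$.
\begin{enumerate}[label=\upshape(\arabic*)]
\item There is exactly one visible ergodic equilibrium state $\mu$.
\item For every $W$ and every Borel set $Z\subset W$ with $0<m_W(Z)<\infty$,
\[
\frac1n\sum_{j=0}^{n-1}\frac{f^j_*(m_W|_Z)}{m_W(Z)}\to\mu\quad\text{in the weak* topology.}
\]
\item There is $c>0$ such that $\mu(T_n(x,r))\ge c\,w_n(x)$ for all sufficiently long good segments $(\hat x,n)$ with ends in $O$.
\end{enumerate}
\end{theorem}

Call $W$ \emph{$\mu$-transverse} if, for a set of $x$ of positive measure, $W^s(x)$ crosses $W$ transversally at a point of $\Lambda$. Typical unstable manifolds have this property. For $y\in W^u(x)$ put $\Delta(x,y)=\sum_{j\ge1}(\ph(f^{-j}y)-\ph(f^{-j}x))$.

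\begin{theorem}\label{thm:converse}
Let $\mu$ be any ergodic hyperbolic equilibrium state with $k$ positive exponents, and let $\C$ be adapted to $\mu$.
\begin{enumerate}[label=\upshape(\arabic*)]
\item We have $m_W\ne0$ if and only if $W$ is $\mu$-transverse, and $\mu$ is the measure produced by Theorem \ref{thm:main}.
\item For $\mu$-a.e.\ $x$, the measure $m=m_{W^u(x)}$ is nonzero and locally finite, and on $\xi(x)$ we have
\[
d\mu_x(y)=\frac{e^{\Delta(x,y)}\,dm(y)}{\int_{\xi(x)}e^{\Delta(x,z)}\,dm(z)}.
\]
\end{enumerate}
\end{theorem}

Suppose that $\Lambda$ is a transitive hyperbolic set. Take $O$ to be a neighborhood of the unstable bundle, $\chi$ small, and $\ell$ large. Then $W_n=W\cap\Lambda$ for every $n$ and every local unstable leaf $W$. By the $u$-Gibbs property of \cite{CPZ19}, $m_W$ agrees with the reference measure of that paper up to a bounded factor. We thus recover the convergence, the uniqueness, and the description of conditional measures in \cite[Theorem 4.11]{CPZ19}.

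Now let $f$ be $C^\infty$ and $\Lambda=M$, with $M$ isometrically embedded in a Euclidean space. A \emph{$j$-cell of class $s$} is a $C^s$ map $\sigma\colon[0,1]^j\to M$ whose derivatives of orders $1,\dots,s$ have norm at most $1$. Define
\[
P_j(f)=P+\inf_s\sup_{\tau>0}\limsup_{n\to\infty}\frac1n\log\sup_\sigma\ZZ_n(\im\sigma,\tau),
\]
where $\sigma$ ranges over $j$-cells of class $s$. Then $P_0(f)$ is the maximum of $\int\ph$ over invariant measures. For $\ph=0$, $P_j(f)$ is the $j$-dimensional entropy of \cite{Buz09}. Write $\chi_1(\mu)\ge\chi_2(\mu)\ge\cdots$ for the Lyapunov exponents.

\begin{theorem}\label{thm:smooth}
Let $f$ be $C^\infty$ and $\Lambda=M$. Assume that $P_{k-1}(f)<P$, and that $\sup\chi_{k+1}(\mu)<0$, the supremum being over ergodic equilibrium states. The second assumption holds if $P_{\dim M-k-1}(f^{-1})<P$.
\begin{enumerate}[label=\upshape(\arabic*)]
\item The set of ergodic equilibrium states is finite and nonempty. Each of them is hyperbolic with $k$ positive exponents.
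\item Suppose that there is only one, $\mu$, and let $\C$ be adapted to it. For every $C^\infty$ manifold $W$ of dimension $k$ and every compact $A\subset W$, we have $m_W(A)<\infty$ and
\[
\int_Ae^{S_n\ph}\,\Jac(f^n|_W)\,d\vol_W\le Ce^{nP}\quad\text{for all }n\ge0.
\]
For some $s$, both bounds are uniform over all $W$ and all images $A$ of $k$-cells of class $s$ in $W$. If the interior of $A$ is $\mu$-transverse, then the integral is also at least $ce^{nP}$.
\end{enumerate}
\end{theorem}

For $\ph=0$, part (1) applies to every entropy-hyperbolic $C^\infty$ diffeomorphism in the sense of \cite{Buz09}. A transitive $C^\infty$ surface diffeomorphism has at most one ergodic equilibrium state of positive entropy \cite{BCS22}, so we also get the following.

\begin{corollary}
Let $f$ be a transitive $C^\infty$ surface diffeomorphism, and let $\ph$ be H\"older with $P>P_0(f)$. Then Theorem \ref{thm:smooth}(2) applies with $k=1$. On every compact smooth arc the reference measure is finite. If the interior of the arc is $\mu$-transverse, this measure is nonzero and its normalized averaged pushforwards converge to $\mu$. For $\ph=0$, the $n$th iterate of such an arc has length between $ce^{nh}$ and $Ce^{nh}$, where $h$ is the topological entropy.
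\end{corollary}

\begin{remark}\label{rmk:sharp}
Hyperbolicity cannot be dropped from Theorem \ref{thm:converse}. Let $f$ be the product of a hyperbolic toral automorphism and an irrational rotation. Choose the rotation and a smooth function $\ph$ of mean zero on the circle so that $\ph$ is not a measurable coboundary \cite{Fur}. Then volume is the unique equilibrium state. A measurable family of leaf measures that is equivalent to leaf volume and scales by $e^{P-\ph}$ would make $\ph$ a coboundary over $f$. The Birkhoff sums of $\ph$ would then be tight, so $\ph$ would be a coboundary over the rotation \cite{MS}, a contradiction.

The gap $P_{k-1}(f)<P$ cannot be dropped from Theorem \ref{thm:smooth}(2). If the equilibrium state is a saddle fixed point on a surface, then the upper bound fails for a smooth arc that crosses its local stable manifold transversally infinitely often.

We do not prove that the normalized integrals in Theorem \ref{thm:smooth} converge, and we do not treat that theorem in finite smoothness.
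\end{remark}

\section{Shadowing and counting}\label{sec:counting}

Along an orbit of $\hat f$ we use exponential charts, with coordinates $z=(u,v)\in E_j\oplus E_j^\perp$. In these coordinates the derivative has the form $L_j(u,v)=(A_ju+B_jv,D_jv)$, with $\|B_j\|\le e^b$.

\subsection{A linear estimate}

\begin{lemma}\label{lem:linear}
Let $j$ range over $\mathbb Z$ or over $[0,n]$. Let $g_j\ge0$ satisfy $|g_{j+1}-g_j|\le1$ and vanish at the endpoints. Suppose that
\begin{equation}\label{eq:products}
\|(A_{j-1}\cdots A_i)^{-1}\|,\ \|D_{j-1}\cdots D_i\|\le e^{3\ell-\chi(j-i)/2+\eps g_i}\qquad(i\le j).
\end{equation}
Let $p_j>0$ satisfy $|\log(p_{j+1}/p_j)|\le\lambda$, and let $|e_j|\le p_je^{-2\eps g_j}$. In the finite case, prescribe $v_0$ and $u_n$ with $|v_0|\le p_0$ and $|u_n|\le p_n$. Then $z_{j+1}=L_jz_j+e_j$ has a solution with $|z_j|\le C_0p_j$, where $C_0=C_0(\chi,\ell)\ge1$. This solution is linear in the data, and is the only solution in the finite case.
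\end{lemma}

\begin{proof}
The solution is
\[
v_j=\sum_{i<j}D_{j-1}\cdots D_{i+1}e_i^v,\qquad u_j=-\sum_{i\ge j}(A_i\cdots A_j)^{-1}(B_iv_i+e_i^u),
\]
plus the terms $D_{j-1}\cdots D_0v_0$ and $(A_{n-1}\cdots A_j)^{-1}u_n$ in the finite case. Since $\lambda+\eps<\chi/2$, summing geometric series gives first $|v_j|\le Cp_je^{-\eps g_j}$ and then $|u_j|\le Cp_j$.
\end{proof}

Put $n_0=\lceil4\ell/\chi\rceil$, and call a segment \emph{long} if its length is at least $n_0$. A \emph{$\delta$-chain} is a sequence of good segments of positive length, each starting within $2\delta$ of the end of the previous one, such that of any two consecutive segments at least one is long. Its \emph{weight} is the product of the weights of its segments. Its \emph{$\rho$-tube} is the set of points whose orbits run successively through the $\rho$-tubes of its segments.

\begin{lemma}\label{lem:shadow}
For every small $\rho>0$ there is $\delta(\rho)>0$ such that the $\rho$-tube of every bi-infinite $\delta(\rho)$-chain meets $\Lambda$.
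\end{lemma}

\begin{proof}
Let $g_j$ be the distance from $j$ to the nearest junction. At each junction, identify the two tangent spaces by an isometry that matches the planes and is $O(\delta)$-close to parallel transport. An interval $[i,j)$ meets at most $2(j-i)/n_0+3$ segments, and every piece of it but the first starts at a junction. This gives \eqref{eq:products}.

In the charts, $f=L_j+R_j$. Here $R_j(0)=0$, except just before a junction, where $|R_j(0)|\le C\delta$. On the set $|z|\le\rho e^{-\lambda g_j}$ we have $\|DR_j\|\le C(\rho^\alpha+\delta)e^{-2\eps g_j}$, because $\alpha\lambda\ge2\eps$. Apply Lemma \ref{lem:linear} with $p_j$ proportional to $e^{-\lambda g_j}$ and with $e_j=R_j(z_j)$. For small $\rho$ and then small $\delta\le\rho/4$, this defines a contraction of the ball $\{\sup_je^{\lambda g_j}|z_j|\le\rho/2\}$ into itself. Its fixed point is an orbit in the $\rho$-tube, which lies in $\Lambda$ by local maximality.
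\end{proof}

\subsection{Discs along good segments}
Put $\kappa=1/(4C_0)$. Say that $W$ is \emph{$q$-straight} at $x$ if some neighborhood $V=V(x)$ of $x$ in $W$ is, in the chart at $\hat x$, the graph of a $\kappa$-Lipschitz function over the closed $q$-ball of $T_xW$. Then $V$ contains the intrinsic $q/2$-ball. Each compact subset of $W$ consists of $q$-straight points for some $q>0$.

\begin{lemma}\label{lem:piece}
There are $C_1\ge1$ and $\rho_0,q_1>0$, depending on $\chi$ and $\ell$, with $q_1\le C_1\rho_0\le1$ and the following property. Let $W$ be $q$-straight at $x$, let $(\hat x,n)$ be good with $n\ge n(q)$, and put $B=B_n^W(x,C_1\rho_0)$.
\begin{enumerate}[label=\upshape(\alph*)]
\item For $0<t\le\rho_0$ we have $B_n^W(x,t/C_1)\subset V\cap T_n(x,t)\subset B_n^W(x,C_1t)$.
\item We have $B\subset V$, and $d(f^jx,f^jy)\le e^{-\lambda(n-j)}$ for $y\in B$ and $0\le j\le n$.
\item The manifold $f^nW$ is $q_1$-straight at every point of $f^nB$, and $(B,d_n^W)$ is $2$-bi-Lipschitz to a subset of $\mathbb R^k$.
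\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small $\rho_*>0$. For $y,y'\in V\cap T_n(x,\rho_*)$, let $z_j=(u_j,v_j)$ be the difference of the coordinates of $f^jy$ and $f^jy'$. With $g_j=\min(j,n-j)$, we have $z_{j+1}=L_jz_j+e_j$, where $|e_j|\le C\rho_*^\alpha e^{-2\eps g_j}|z_j|$. Also $|v_0|\le\kappa|u_0|$.

Put $\Theta=\max_je^{\lambda(n-j)}|z_j|$. Lemma \ref{lem:linear} gives $\Theta\le C_0\max(C\rho_*^\alpha\Theta,\kappa\Theta,|u_n|)$. For small $\rho_*$ it follows that
\begin{equation}\label{eq:apriori}
|z_j|\le C_0e^{-\lambda(n-j)}|u_n|.
\end{equation}
The formula for $v_n$ then gives $|v_n|\le C(\rho_*^\alpha+e^{-\chi n/2})|u_n|\le\kappa|u_n|/10$, for small $\rho_*$ and large $n$.

Let $\Omega$ be the set of interior points of $V$ that satisfy the tube inequalities strictly. By \eqref{eq:apriori}, the $u$-coordinate of $f^ny$ is a $C^1$ diffeomorphism from $\Omega$ onto an open set. Take $y'=x$ in \eqref{eq:apriori}. For $n\ge n(q)$, we see that the preimage of the closed ball of radius $\rho_*/(2C_0)$ is compact, so the image contains this ball. Over it, $f^n\Omega$ is a $(\kappa/10)$-Lipschitz graph. With $C_1=3C_0$ and $\rho_0=\rho_*/(100C_0^2)$, all three claims follow from this and \eqref{eq:apriori}.
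\end{proof}

We take $\rho_0$ small enough for Lemma \ref{lem:shadow}, take $n(q)\ge n_0$, and fix
\[
r_0=\rho_0/(10C_1),\qquad\rho=r/(10C_1),\qquad\delta(\chi,\ell,r)=\delta(\rho).
\]

\subsection{The counting estimate}
Let $O$ be $\delta$-linked. By compactness, $O$ has a finite partition such that for each ordered pair of its elements, one good segment links all points of the first to all points of the second. We call these finitely many segments \emph{connectors}. Connectors of length zero are omitted from chains.

\begin{proposition}\label{prop:kraft}
Let $0<t\le\rho_0$ and let $O$ be $\delta(t)$-linked. There is $C$ with the following property. Consider any family of $\delta(t)$-chains with ends in $O$, each having at most three segments, of which the first and last are long. If their $t$-tubes are pairwise disjoint, then their total weight is at most $C$.
\end{proposition}

\begin{proof}
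We may assume that the family is finite. Splitting it into boundedly many parts, we may also assume that one connector links the end of every chain to the start of every chain. Let $S$ be the total weight, and let $L$ bound the length of a chain followed by the connector. The tubes are compact, so their mutual distances exceed some $\tau>0$.

Given a word $\mathbf c_1,\dots,\mathbf c_p$ of chains, follow each letter by the connector and repeat periodically. Let $n\le pL$ be the total length of one period. Lemma \ref{lem:shadow} gives a point $z\in\Lambda$ in the tube, and $w_n(z)$ is at least $C^{-p}$ times the product of the weights of the $\mathbf c_i$. Here $C$ does not depend on the family.

For two distinct words, the first letters that differ start at the same time. At that time the two orbits lie in different tubes. Hence the words with a given total length $n$ produce an $(n,\tau)$-separated set, and
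\[
(S/C)^p\le\sum_{n\le pL}\ZZ_n(\Lambda,\tau)\le e^{o(p)}.
\]
Letting $p\to\infty$ gives $S\le C$.
\end{proof}

\begin{corollary}\label{cor:count}
Let $E\subset W$ have intrinsic diameter at most $q/2$, and let $n\ge n(q)$. Suppose that for each $z\in E$, the manifold $W$ is $q$-straight at $z$ and $(\hat z,n)$ is good with ends in $O$. If $E$ is $t$-separated for $d_n^W$, then $\sum_{z\in E}w_n(z)\le C$, where $C$ depends only on $\C$ and $t$.
\end{corollary}

\begin{proof}
If the $\rho$-tubes of $z,z'\in E$ meet, then $z'\in V(z)\cap T_n(z,2\rho)\subset B_n^W(z,r/5)$. So Proposition \ref{prop:kraft} applies when $t\ge r$. For $t<r$, pass to a maximal $r$-separated subset. By Lemma \ref{lem:piece}, each $r$-ball around one of its points contains boundedly many points of $E$, and these have comparable weights.
\end{proof}

\section{Basic properties of reference measures}\label{sec:measures}

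For $Z\subset W$, let $\Sigma_n(Z)$ be the supremum of $\sum_{z\in E}w_n(z)$ over sets $E\subset Z\cap W_n$ that are $r$-separated for $d_n^W$. Put $\Sigma(Z)=\limsup_n\Sigma_n(Z)$.

\begin{lemma}\label{lem:late}
Let $Z\subset W_j$ be compact. Then $\Sigma(Z)<\infty$. For $z\in Z\cap W_n$, the diameter of $B=B_n^W(z,C_1\rho_0)$ in $W$ tends to zero uniformly as $n\to\infty$. For all large $n$, the weight $w_n$ varies on $B$ by a factor at most $C$, and $\Sigma(B\cap W_n)\le Cw_n(z)$. Here $C$ depends only on $\C$.
\end{lemma}

\begin{proof}
The first claim follows from Corollary \ref{cor:count}, after cutting $f^jZ$ into finitely many small sets. The next two follow from Lemma \ref{lem:piece}(b), applied to $f^jW$. By Lemma \ref{lem:piece}(c), the set $f^n(B\cap W_n)\subset(f^nW)_0$ is a union of boundedly many sets of $q_1$-straight points, each of diameter at most $q_1/2$. Corollary \ref{cor:count} applied to these sets gives the last claim.
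\end{proof}

The balls in \eqref{eq:def} have diameter at most $1/N$. Hence $m_W$ is a metric outer measure, and so it is a Borel measure.

\begin{lemma}\label{lem:compare}\leavevmode
\begin{enumerate}[label=\upshape(\alph*)]
\item For every Borel set $Z\subset W$ we have $m_W(Z\cap W^\theta)\le\theta^{-1}\Sigma(Z)$.
\item If a Borel measure $\omega$ is carried by $W^*$ and satisfies $\omega(Z)\le\Sigma(Z)$ for all Borel sets $Z$, then $\omega\le Cm_W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By continuity from below, we may assume that $Z$ is relatively compact, and that each of its points has more than $\theta N'$ hyperbolic times in $[0,N')$ for all $N'\ge N_0$. Let $E_n$ be a maximal $r$-separated subset of $Z\cap W_n$. Given $N$, Lemma \ref{lem:late} provides $N_1\ge N$ such that the balls $B_n^W(y,r)$ with $y\in E_n$ and $n\ge N_1$ have diameter at most $1/N$. Use these balls for $N_1\le n<N'$, each with coefficient $1/(\theta N'-N_1)$, and let $N'\to\infty$.

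(b) It suffices to consider Borel sets $Z\subset W^*$ that lie in a compact subset of some $W_j$. Suppose that $n$ is large and that $U=B_n^W(y,r)\cap W_n$ contains a point $z\in Z$. Then $U\subset B_n^W(z,2r)$, so Lemma \ref{lem:late} gives $\omega(U)\le Cw_n(y)$. Now integrate the covering inequality over $Z$ with respect to $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Lemmas \ref{lem:late} and \ref{lem:compare}(a) give $\sigma$-finiteness. If $n\ge1$ is a hyperbolic time for $\hat z$, then $n-1$ is one for $\hat f\hat z$. Conversely, suppose that $j$ is a hyperbolic time for $\hat f\hat z$. Then $a_t(\hat z)\le b+\ell-\chi(t-1)+\eps j$ for all $t$, so the converse implication holds as soon as $\eps n\ge b+\chi+\eps j$. Also $fB_n^W(y,r)=B_{n-1}^{fW}(fy,r)$ and $w_n(y)=e^{\ph(y)-P}w_{n-1}(fy)$. Hence, if $fZ\subset(fW)_j$, fine covers of $Z$ correspond to fine covers of $fZ$. Cutting $Z$ into countably many such sets, on each of which $\ph$ is nearly constant, gives the scaling law.
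\end{proof}

We will use the following reduction. If a Borel set has positive $m_W$-measure, then after replacing $W$ and the set by an iterate, it contains a compact set $Z\subset W_0\cap W^\theta$ with $0<m_W(Z)<\infty$, for some $\theta>0$. We may take $Z$ as small as we like, and $\Sigma(Z)>0$ by Lemma \ref{lem:compare}(a).

\section{Geometric construction of equilibrium states}\label{sec:construction}

\subsection{Existence}

\begin{proposition}\label{prop:exist}
If $m_W\ne0$, then there is a visible ergodic equilibrium state.
\end{proposition}

\begin{proof}
Take a small compact set $Z\subset W_0\cap W^\theta$ as above, and let $\omega$ be the normalized restriction of $m_W$ to $Z$. We claim that for all large $n$ and $t$, and all $y\in M$,
\begin{equation}\label{eq:upper-omega}
\omega\big(W_n\cap W_{n+t}\cap f^{-n}T_t(y,\rho_0/2)\big)\le Cw_t(y).
\end{equation}
By Corollary \ref{cor:count}, $Z\cap W_n$ is covered by balls $B_n^W(z,q_1/4)$ with $z\in Z\cap W_n$ and bounded total weight. Consider the points of $Z$ that lie in one such ball and in the set in \eqref{eq:upper-omega}, and let $z'$ be one of them. Lemma \ref{lem:piece}(a), applied to $f^nW$, places all of them in $B^W_{n+t}(z',C_1\rho_0)\cap W_{n+t}$. By Lemmas \ref{lem:late} and \ref{lem:compare}(a), this set has $\omega$-measure at most $Cw_{n+t}(z')\le Cw_n(z)w_t(y)$. Summing over the balls proves the claim.

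Let $F$ be the product of $\hat f$ and the shift, acting on $\hat\Lambda\times\{0,1\}^{\mathbb Z}$. Lift $\omega$ by sending $z$ to $\hat z$ together with the indicator function of its hyperbolic times. Let $\tilde\omega$ be a limit point of the averaged pushforwards, and let $G$ be the clopen set on which the zeroth symbol is $1$. Then $\tilde\omega(G)\ge\theta$. Since \eqref{eq:hyp} is a closed condition, almost every point of $G$ projects into $\K$. Passing to the limit in \eqref{eq:upper-omega} on open sets gives
\begin{equation}\label{eq:upper-limit}
\tilde\omega\big(G\cap F^{-t}G\cap T_t(y,\rho_0/4)\big)\le Cw_t(y).
\end{equation}

Project $\tilde\omega$ to $\hat\Lambda$, restrict it to the orbit of $\K$, and normalize to get a measure $\mu'$. Its ergodic components are hyperbolic with $E=E^u(x)$, so we may regard $\mu'$ and $\K$ as living on $\Lambda$. The first return time $R$ to $\K$ is integrable on $\K$. Fix a small $\rho'>0$. Ma\~n\'e's lemma \cite{Man} gives a countable partition $\mathcal P$ of finite entropy such that $\operatorname{diam}\mathcal P(x)\le\rho'e^{-2bR(x)}$ for a.e.\ $x\in\K$. Put $\mathcal P_t=\bigvee_{j=0}^tf^{-j}\mathcal P$.

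Suppose that $x,f^tx\in\K$ and $y\in\mathcal P_t(x)$. Then $d(f^jx,f^jy)\le\rho'e^{-\lambda g_j}$, where $g_j$ is the distance from $j$ to the set of visits of $x$ to $\K$. The bound \eqref{eq:products} holds with this $g$. Apply Lemma \ref{lem:linear} with $p_j$ proportional to $e^{-\lambda\min(j,t-j)}$, and absorb the nonlinear terms as in the proof of \eqref{eq:apriori}. For small $\rho'$, this gives $y\in T_t(x,C_0\rho')\subset T_t(x,\rho_0/4)$.

Given $\gamma>0$ and $t_0$, let $G'$ be the set of points of $G$ whose projection $x$ satisfies $\mu'(\mathcal P_t(x))\ge e^{\gamma t}w_t(x)$ for all $t\ge t_0$. Summing \eqref{eq:upper-limit} over atoms gives $\tilde\omega(G'\cap F^{-t}G')\le Ce^{-\gamma t}$. Since $\tilde\omega$ is invariant, this forces $\tilde\omega(G')=0$. By the Shannon--McMillan--Breiman and Birkhoff theorems, for almost every point of $G$, the ergodic component $\mu$ of its projection satisfies $h_\mu(f)+\int\ph\,d\mu\ge P$. Almost all of these components are visible.
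\end{proof}

\subsection{Conditional measures of equilibrium states}

\begin{proposition}\label{prop:conformal}
Let $\mu$ be an ergodic hyperbolic equilibrium state with $k$ positive exponents. There are a measurable function $\Phi$ and a locally finite measure $\nu$ on each typical unstable manifold such that
\[
\nu(fA)=\int_Ae^{P-\ph}\,d\nu,\qquad d\mu_x=e^{\Phi(x)+\Delta(x,\cdot)}\,d\nu\quad\text{on }\xi(x).
\]
\end{proposition}

\begin{proof}
The functions $c_n(x)=\log\mu_x((f^{-n}\xi)(x))-\log w_n(x)$ form an additive cocycle, and $\int c_1\,d\mu=0$ by \ref{H2}. We show that this cocycle is a coboundary.

For this proof only, choose $\chi$ and $\ell$ with $\hat\mu(\Pi)>0$. Choose $q\le\rho_0$ and a set $K$ of positive measure that lifts into $\Pi$, such that for $x\in K$ the leaf $W^u(x)$ is $q$-straight at $x$ and $B^u(x,q)\subset\xi(x)$. Put $\rho'=q/(2C_1)$. Shrink $K$ so that its lift has diameter less than $\delta(\rho')$.

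Let $Z$ be a subset of $K\cap\xi(x_0)$ of leaf diameter at most $q/2$, and let $t>0$. Consider the atoms $(f^{-n}\xi)(x)$ with $x\in Z$, $n\ge n(q)$, $f^nx\in K$, and $c_n(x)<-t$. Any two are nested or disjoint. Let $(f^{-n_i}\xi)(x_i)$ be a disjoint subfamily with the same union.

The tubes $T_{n_i}(x_i,\rho')$ are pairwise disjoint. Indeed, if two of them meet and $n_i\le n_j$, then by Lemma \ref{lem:piece}(a),
\[
x_j\in V(x_i)\cap T_{n_i}(x_i,2\rho')\subset f^{-n_i}B^u(f^{n_i}x_i,q)\subset(f^{-n_i}\xi)(x_i).
\]
By Proposition \ref{prop:kraft}, the union of the atoms has $\mu_{x_0}$-measure at most $e^{-t}\sum_iw_{n_i}(x_i)\le Ce^{-t}$. Letting $t\to\infty$, we see that
\[
\Phi(x)=\inf\{c_n(x):n\ge0,\ f^nx\in K\}
\]
is finite almost everywhere on $K$, and hence almost everywhere.

By definition, $c_1+\Phi\circ f-\Phi\ge0$. The Birkhoff averages of this function tend to $0$ along the returns to any set on which $\Phi$ is bounded, so the function vanishes almost everywhere. Thus
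\begin{equation}\label{eq:cobound}
\mu_x((f^{-n}\xi)(x))=w_n(x)e^{\Phi(x)-\Phi(f^nx)}.
\end{equation}
Define $d\nu=e^{-\Phi}d\mu_x$ on $\xi(x)$. For $A\subset(f^{-1}\xi)(x)$ we have $\mu_{fx}(fA)=\mu_x(A)/\mu_x((f^{-1}\xi)(x))$, so \eqref{eq:cobound} gives the scaling law. That law extends $\nu$ consistently to $W^u(x)=\bigcup_nf^n\xi(f^{-n}x)$.

For $y\in\xi(x)$, the left side of \eqref{eq:cobound} is the same at $f^{-n}x$ and at $f^{-n}y$. Hence
\[
\Phi(y)-\Phi(x)=S_n\ph(f^{-n}y)-S_n\ph(f^{-n}x)+\Phi(f^{-n}y)-\Phi(f^{-n}x).
\]
Take a compact set of measure $>1/2$ on which $\Phi$ is continuous. Typical $x$ and $y$ visit it simultaneously at infinitely many negative times, so $\Phi(y)-\Phi(x)=\Delta(x,y)$. Since $\Delta(x,\cdot)$ is bounded on $\xi(x)$, we get $\nu(\xi(x))<\infty$. Every compact subset of $W^u(x)$ lies in some $f^n\xi(f^{-n}x)$, so $\nu$ is locally finite.
\end{proof}

For the rest of this section, $\mu$ is a visible ergodic equilibrium state. Choose a compact set $K$ of typical points with $\mu(K)>0$, whose lift is compact and lies in $\K$. We take the lift inside one element of the partition of $O$, and inside $\Pi\cap\Int O$ if $\C$ is adapted to $\mu$. Shrinking $K$, we find $q$ and $C$ such that for $x\in K$:
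\begin{itemize}
\item $W^u(x)$ is $q$-straight at $x$, and $K\cap\xi(x)\subset V(x)$;
\item $|\Phi(x)|\le C$, and $\nu(f^{-n}B^u(x,1))\le Cw_n(f^{-n}x)$ for all $n\ge0$.
\end{itemize}
We record two consequences. First, for all $y\in M$ and $n\ge n(q)$,
\begin{equation}\label{eq:upper-mu}
\mu\big(K\cap f^{-n}K\cap T_n(y,\rho_0/2)\big)\le Cw_n(y).
\end{equation}
Indeed, if $x$ lies in this set, then the part of the set in $\xi(x)$ lies in $K\cap f^{-n}B^u(f^nx,1)$ by Lemma \ref{lem:piece}(a). Second, for every Borel subset $Z$ of a typical leaf,
\begin{equation}\label{eq:nu-sigma}
\nu(Z)\le C\,\Sigma(Z).
\end{equation}
Indeed, covering by $r$-balls around a maximal separated subset gives $\nu(Z\cap f^{-n}K)\le C\Sigma_n(Z)$. Now average over $n$, and use the ergodic theorem and Fatou's lemma.

\subsection{The Gibbs lower bound and convergence}

\begin{proposition}\label{prop:gibbs}
There is $c>0$ such that $\mu(T_t(y,2\rho))\ge c\,w_t(y)$ for every long good segment $(\hat y,t)$ with ends in $O$.
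\end{proposition}

\begin{proof}
Put $T=T_t(y,2\rho)$ and $a=\mu(K)^2/4$. Let $p$ be the length of the connector from the lift of $K$ to $\hat y$. Let $J\ge1$ be an integer with $(J-1)\mu(T)\le a$. By the ergodic theorem there are large times $n_1<\dots<n_J$, with gaps at least $p+t$, such that $\mu(K\cap f^{-n_i}K)\ge2a$. Each set
\[
A_i=(K\cap f^{-n_i}K)\setminus\bigcup_{j<i}f^{-n_j-p}T
\]
has measure at least $a$. Let $E_i\subset A_i$ be a maximal set whose tubes $T_{n_i}(x,\rho)$ are disjoint. The tubes of radius $2\rho$ cover $A_i$, so \eqref{eq:upper-mu} gives $\sum_{x\in E_i}w_{n_i}(x)\ge c$.

For each $i$ and each $x\in E_i$, form the chain consisting of $(\hat x,n_i)$, the connector, and $(\hat y,t)$. Chains with the same $i$ have disjoint $\rho$-tubes. Suppose that the tube of the chain of $x\in E_i$ shares a point $z$ with the tube of a chain of index $j<i$. Then $f^{n_j+p}z$ lies in both $T_t(y,\rho)$ and $T_t(f^{n_j+p}x,\rho)$. So $f^{n_j+p}x\in T$, contrary to $x\in A_i$.

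All the tubes are therefore disjoint, and Proposition \ref{prop:kraft} gives $Jw_t(y)\le C$. This rules out $\mu(T)=0$. Taking $J=\lfloor a/\mu(T)\rfloor+1$ completes the proof.
\end{proof}

\begin{corollary}\label{cor:complete}
Let $Z\subset W_0$ be compact with $\Sigma(Z)>0$. Then for a set of $x$ of positive $\mu$-measure, $W^s(x)$ crosses $W$ transversally at a point of $Z$.
\end{corollary}

\begin{proof}
We may assume that $Z$ is small. For large $n$, Lemma \ref{lem:piece}(a) shows that $r$-separated points of $Z\cap W_n$ have disjoint $2\rho$-tubes. So the compact set $\bigcup_{z\in Z}T_n(z,2\rho)$ has measure at least $c\,\Sigma_n(Z)$. These sets decrease with $n$, and thus their intersection has positive measure. If $x$ lies in the intersection, then by compactness some $z\in Z$ satisfies $d(f^jx,f^jz)\le2\rho e^{-\lambda j}$ for all $j\ge0$. For typical $x$ this gives $z\in W^s(x)$. The crossing is transverse because $T_zW$ is exponentially expanded.
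\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:exist} provides $\mu$, and Proposition \ref{prop:gibbs} gives (3). By Corollary \ref{cor:complete}, every compact $Z\subset W_0$ with $\Sigma(Z)>0$ contains a $\mu$-generic point.

Let $\mu'$ be another visible ergodic equilibrium state. Apply \eqref{eq:nu-sigma} to $\mu'$. This gives such a set $Z$ that consists of $\mu'$-generic points, so $\mu'=\mu$, which proves (1). By the reduction at the end of \S\ref{sec:measures}, the points that are not $\mu$-generic form an $m_W$-null set. Dominated convergence now gives (2).
\end{proof}

\subsection{Reference measures on transverse discs}
From now on $\C$ is adapted to $\mu$. Put $\theta_0=\mu(K)/2$. By \ref{H1} and \ref{H3}, the crossing point in Corollary \ref{cor:complete} belongs to $W^{\theta_0}$ when $x$ is typical. The same reduction as before shows that $m_W$ is carried by $W^{\theta_0}$. Hence, for every $W$ and every Borel set $Z\subset W$,
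\begin{equation}\label{eq:m-sigma}
m_W(Z)\le\theta_0^{-1}\Sigma(Z).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:converse}(1)]
If $m_W\ne0$, then $W$ is $\mu$-transverse by Corollary \ref{cor:complete}. Conversely, let $W$ be $\mu$-transverse. On a set of positive measure, choose a crossing point $\pi(x)\in W\cap W^s(x)\cap\Lambda$ measurably.

Use \ref{H1} and \ref{H3}, and replace $W$ by $f^iW$, where $i$ is a large common time of return to $K$ for a set of positive measure. We obtain $K'\subset K$ with $\mu(K')>0$ and a map $\pi\colon K'\to W_0$ with relatively compact image, such that for every $t$,
\[
x\in T_t(\pi x,\rho)\quad\text{for }x\in K',\qquad\pi(K'\cap f^{-t}K)\subset W_t.
\]
Let $Z\subset W$ be Borel, let $t$ be large, and take a maximal $r$-separated subset of $Z\cap\pi K'\cap W_t$. By Lemma \ref{lem:piece}(a), the tubes of radius $C_1r+\rho\le\rho_0/2$ around its points cover $K'\cap\pi^{-1}Z\cap f^{-t}K$. So \eqref{eq:upper-mu} gives
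\begin{equation}\label{eq:transfer}
\mu(K'\cap\pi^{-1}Z\cap f^{-t}K)\le C\,\Sigma_t(Z\cap\pi K').
\end{equation}
Averaging over $t$ shows that $\omega=\pi_*(\mu|_{K'})$ satisfies $\omega(Z)\le C\Sigma(Z)$. Since $\omega$ is carried by $W^*$, Lemma \ref{lem:compare}(b) gives $m_W\ne0$. Finally, $\mu$ is visible, so it is the measure of Theorem \ref{thm:main}.
\end{proof}

\subsection{Reference measures on typical leaves}
To compare $m_W$ with $\nu$, we must show that $\nu$ misses no hyperbolic part of a leaf.

\begin{lemma}\label{lem:leaf-gibbs}
There is $c>0$ such that $\nu(B^u(y,r/4))\ge c$ for every point $y$ of a typical leaf with $\hat y\in\K$.
\end{lemma}

\begin{proof}
Suppose not. Then for each $i$ there is a set $X_i$ of positive measure such that for $x\in X_i$, some $y(x)\in W^u(x)$ lifts into $\K$ and has $\nu(B^u(y(x),r/4))<1/i$. (Measurability follows from the projection theorem.) Shrinking $X_i$, we may assume that $y(x)\in B^u(x,R_i)$. We may also assume that the $\nu$-measure of $B^u(x,2R_i+1)$, and the backward convergence in \ref{H1} on this ball, are uniform on $X_i$.

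Fix a typical leaf $W$ and an open set $B\subset W$ of $q$-straight points with diameter at most $q/2$, decreasing $q$ if necessary. We choose them so that $B\cap K$ contains a compact set $Z$ with $\nu(Z)>0$, whose points visit each $X_i$ with frequency $\mu(X_i)$.

Call $(z,n)$ a \emph{candidate} if $z\in B$, $n\ge n(q)$, the segment $(\hat z,n)$ is good with ends in $O$, and $\nu(B^u(f^nz,r/4))<1/i$. Consider a finite family of candidates with disjoint $\rho$-tubes. Its total weight is at most $C$. Let $F$ be the union of the sets $V(z)\cap T_n(z,2\rho)\subset B_n^W(z,r/4)$. The scaling law and Lemma \ref{lem:piece}(b) give $\nu(F)\le C/i$, with $C$ independent of $i$ and of the family. Fix $i$ such that $C/i<\nu(Z)/2$. We will enlarge the family so that its weight increases by a fixed amount. Repeating this contradicts the bound on the total weight.

Choose a compact set $Z'\subset Z\setminus F$ with $\nu(Z')\ge\nu(Z)/2$. There are arbitrarily large $n$ with $\nu(Z'\cap f^{-n}X_i)\ge\nu(Z)\mu(X_i)/4$. Let $E$ be a maximal subset of $Z'\cap f^{-n}X_i$ that is $(2R_i+1)$-separated for $d_n^W$. For $x\in E$ put $z(x)=f^{-n}y(f^nx)$. By the uniformity on $X_i$, the sum $\sum_{x\in E}w_n(z(x))$ is at least a positive constant that depends only on $i$ and $Z$.

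For large $n$, each point $z=z(x)$ lies in $B\setminus F$, and $\hat z\in O$. The orbits of $\hat z$ and $\hat x$ are as close as we like up to time $n$, apart from a bounded number of final steps. Since $\hat x\in\Pi$, we get $S_j\beta(\hat z)\le\eps j$ for all $j\le n$. Together with \eqref{eq:beta} and $\hat f^n\hat z\in\K$, this shows that $(\hat z,n)$ is good. So the pairs $(z(x),n)$ are candidates. Their $\rho$-tubes are mutually disjoint because they are $1$-separated for $d_n^W$. These tubes miss the old ones because $z(x)\notin F$ and $n$ exceeds the old lengths.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}(2)]
Let $W$ be a typical leaf and $m=m_W$. By \eqref{eq:nu-sigma} and Lemma \ref{lem:compare}(b), we have $\nu\le Cm$.

For the reverse inequality, let $Z\subset W_j$ be compact. By \ref{H1}, the backward averages of $\beta$ converge uniformly on $Z$ to $\int\beta\,d\hat\mu\le\eps/2$. So by \eqref{eq:beta} and subadditivity, for large $n$ every $z\in Z\cap W_n$ satisfies \eqref{eq:hyp} for negative $i$ as well. That is, $\hat f^n\hat z\in\K$. Lemmas \ref{lem:leaf-gibbs} and \ref{lem:late} then give $\nu(B_n^W(z,r/4))\ge cw_n(z)$. These balls are disjoint for $r$-separated points, and they lie in any given neighborhood of $Z$ when $n$ is large. Thus $\Sigma(Z)\le C\nu(Z)$. By \eqref{eq:m-sigma} and inner regularity, $m\ll\nu$. By \ref{H3}, $\nu$ is carried by a set that is the increasing union of sets on which some hyperbolic time is at most $j$. Splitting that set according to the first hyperbolic time gives $m\le C\nu$.

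It remains to show that $dm/d\nu$ is constant. Since $m\le C\nu$, for a relatively compact Borel set $Z$ we have
\[
m(Z)=\lim_{N\to\infty}\inf\Big\{\sum_ic_iw_{n_i}(y_i)+C\nu\Big(Z\cap\Big\{\sum_ic_i\one_{B_i\cap W_{n_i}}<1\Big\}\Big)\Big\},
\]
where the infimum is over \emph{finite} families as in \eqref{eq:def}, with no covering requirement. One inequality follows from subadditivity. For the other, multiply a countable cover by a factor slightly larger than $1$ and truncate it.

Take $Z=(f^{-n}\xi)(x)$. After discarding a null set, the expression in braces is Borel in $x$ and in the finitely many parameters. By the projection theorem, $m((f^{-n}\xi)(x))$ is therefore measurable in $x$. The martingale theorem shows that $m((f^{-n}\xi)(x))/\nu((f^{-n}\xi)(x))$ converges almost everywhere to $dm/d\nu$, so this density is measurable. It is $f$-invariant because $m$ and $\nu$ obey the same scaling law. Hence it is constant, and Proposition \ref{prop:conformal} gives the formula.
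\end{proof}

\section{Uniform bounds for smooth systems}\label{sec:smooth}

We now prove Theorem \ref{thm:smooth}. Fix $\eta_0\in(0,1)$ with $P_{k-1}(f)<P-5\eta_0$. Cells have class $s\ge2$ unless we say otherwise, and constants may depend on $s$. We use the fact that entropy is upper semicontinuous \cite{New}, so that equilibrium states exist.

\subsection{Covers by cells}
We use Yomdin's theorem in the following form \cite{Yom,Gro,Buz97}.

\begin{quote}
\emph{For every $\gamma>0$ and all large $s$ there are $\tau,C>0$ such that, for every cell $\sigma$ and every Bowen ball $B$ of order $n$ and radius at most $\tau$, the set $\sigma^{-1}B$ is covered by the images of at most $Ce^{\gamma n}$ self-maps $\psi$ of the cube, for each of which $f^i\sigma\psi$ is a cell for all $0\le i\le n$.}
\end{quote}

Let $W$ be a $C^\infty$ submanifold and $A\subset W$. Let $Y_n(A)$ be the infimum of $\sum_i\sup_{A_i}w_n$ over finite covers of $A$ by sets $A_i$ such that $f^nA_i$ lies in the image of a cell in $f^nW$, of the same dimension as $W$. Write $Y_n^1\le Y_n$ for the same quantity defined with cells of class $1$. Covers can be composed: for any cover $\{A_i\}$ of $A$,
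\begin{equation}\label{eq:compose}
Y_{n+t}(A)\le\sum_i\big(\sup\nolimits_{A_i}w_n\big)\,Y_t(f^n(A\cap A_i)),
\end{equation}
and likewise for $Y^1$.

Apply Yomdin's theorem with $\gamma/2$, and take $\tau$ so small that $w_n$ varies by at most $e^{\gamma n/2}$ on Bowen balls. For all large $s$ and every $A\subset\im\sigma$, we get
\begin{equation}\label{eq:yomdin}
Y_n(A)\le Ce^{\gamma n}\ZZ_n(A,\tau),\qquad Y_n(\im\sigma)\le Ce^{2\gamma n}.
\end{equation}
We always take $\gamma<\eta_0$. The same covers and the area formula show that every $(k-1)$-cell $\sigma$ satisfies
\begin{equation}\label{eq:lowvol}
\int(w_n\circ\sigma)\,\Jac(f^n\sigma)\le Ce^{-3\eta_0n}.
\end{equation}

Let $\mu$ be ergodic. Consider its unstable lamination, or one of its strong unstable laminations; the leaves are $C^\infty$. By \cite{LY}, there is a partition $\xi'$ as in \ref{H2} subordinate to this lamination, and $h'=H_\mu(f^{-1}\xi'\,|\,\xi')$ is the entropy along it. Moreover, $h_\mu(f)-h'$ is at most the sum of the remaining positive exponents.

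\begin{lemma}\label{lem:entropy}
If $A$ has positive conditional measure in a typical atom of $\xi'$, then $\limsup\frac1n\log Y_n(A)\ge h'+\int\ph\,d\mu-P$.
\end{lemma}

\begin{proof}
Fix $\gamma'>0$. By the ergodic theorem we may shrink $A$ so that, for all large $n$ and all $x\in A$, the atom $(f^{-n}\xi')(x)$ has conditional measure at most $e^{-n(h'-\gamma')}$ and $S_n\ph(x)\ge n(\int\ph\,d\mu-\gamma')$. Let $K$ be a set of positive measure on which $\xi'(x)$ contains a leaf ball of fixed radius around $x$. For infinitely many $n$, the set $A\cap f^{-n}K$ has conditional measure at least $c$. A cell meets only boundedly many atoms of $\xi'$ at points of $K$. So every cover in the definition of $Y_n(A)$ has at least $ce^{n(h'-\gamma')}$ members that meet $A$.
\end{proof}

Let $\mu$ be an ergodic equilibrium state. Apply the lemma and \eqref{eq:yomdin} to the lamination for the exponents larger than $\max(\chi_k(\mu),0)$, which has dimension less than $k$. This gives
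\begin{equation}\label{eq:exponent}
P\le P_{k-1}(f)+\dim M\cdot\max(\chi_k(\mu),0),
\end{equation}
the analogue for pressure of an inequality of Buzzi \cite{Buz09}. So $\chi_k(\mu)$ is positive and bounded away from zero. The same argument for $f^{-1}$ shows that $P_{\dim M-k-1}(f^{-1})<P$ implies $\sup\chi_{k+1}(\mu)<0$. We may thus fix $\chi$ such that every ergodic equilibrium state has $k$ exponents above $2\chi$ and all others below $-2\chi$.

\subsection{Thin and critical points}
From now on $\dim W=k$. Let $\sigma$ be a cell in $W$ and let $\zeta>0$ be small. A point of $\im\sigma$ is \emph{$\zeta$-thick} for $\sigma$ if it equals $\sigma(u)$, where $u$ is at distance at least $\zeta$ from the boundary of the cube and $D\sigma(u)$ has smallest singular value at least $\zeta$. The other points of $\im\sigma$ are \emph{$\zeta$-thin}. A point of $W$ is \emph{$\zeta$-regular} if it is $\zeta$-thick for some cell in $W$.

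At a thick point, $\sigma$ embeds $B(u,\zeta/2)$ and shrinks lengths there by a factor no worse than $\zeta/2$. So $\sigma(B(u,\zeta/2))$ contains the intrinsic $\zeta^2/4$-ball, and the intrinsic $\zeta^2/8$-ball has volume at least $c\zeta^{3k}$. Moreover, $W$ is $q(\zeta)$-straight at such a point.

\begin{lemma}\label{lem:thin}
For large $s$ and $n\ge n(s)$, the set $A$ of $e^{-2bn}$-thin points of any cell satisfies $Y_n(A)\le e^{-\eta_0n}$.
\end{lemma}

\begin{proof}
Put $\zeta=e^{-2bn}$. Cut $[0,1]^k$ into at most $C\zeta^{-k/(s-1)}$ cubes, on each of which $\sigma$ is $\zeta$-close in $C^1$ to a polynomial $Q$ of degree less than $s$. In one such cube, let $X$ be the set of $u$ that admit a vector $v$ with $\max_i|v_i|=1$ and $|DQ(u)v|\le C\zeta$. For suitable $C$, it contains every point at which $D\sigma$ has a singular value below $\zeta$.

We use semialgebraic choice and cell decomposition, uniformly in the parameters \cite{vdD}. They give a closed semialgebraic set $X_0$ in the cube, of dimension less than $k$ and bounded complexity, which contains the boundary and has the following property. The set $X\setminus X_0$ is a union of components of the complement of $X_0$. On each of them $v(u)$ can be chosen continuously, with one fixed coordinate equal to $1$.

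An integral curve of $v$ reaches $X_0$ within time $1$, and along it $\sigma$ moves by at most $C\zeta$. Hence every thin point is within $C\zeta$ of one of the sets $\sigma(X_0)$. By the Yomdin--Gromov algebraic lemma \cite{Gro,Bur}, each $\sigma(X_0)$ is covered by boundedly many $(k-1)$-cells.

Moving a point by $C\zeta$ moves its first $n$ iterates by at most $Ce^{-bn}$, and changes its weight by a bounded factor. So for large $n$ we have $\ZZ_n(A,\tau)\le Ce^{2bkn/(s-1)}e^{-5\eta_0n}$. Now apply \eqref{eq:yomdin}.
\end{proof}

Let $\Gamma_n\subset\hat M$ be the open set of $(x,E)$ such that $|Df^nv|<|v|$ for some $v\in E$. Put $c_0=\eta_0/(2b(3k+1))$, $n'=\lfloor c_0n\rfloor$, and $L=n+n'$.

\begin{lemma}\label{lem:critical}
Put $\eta=c_0\eta_0/4$. For large $s$ and $n\ge n(s)$, every cell $\sigma$ in $W$ satisfies $Y_L(\{x\in\im\sigma:\hat x\in\Gamma_n\})\le e^{-\eta L}$.
\end{lemma}

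\begin{proof}
Take $\gamma\le c_0\eta_0/8$ and $\zeta=e^{-2bn'}$. Cover $\im\sigma$ using the cells $\sigma\psi$ from Yomdin's theorem, with total weight at most $Ce^{2\gamma n}$. Consider first the points $x$ such that $f^nx$ is $\zeta$-thin for the corresponding cell $f^n\sigma\psi$. By \eqref{eq:compose} and Lemma \ref{lem:thin}, they contribute at most $Ce^{2\gamma n-\eta_0n'}$ to $Y_L$.

Let $A$ be the set of the remaining points with $\hat x\in\Gamma_n$. For $x\in A$, write $x=\sigma\psi(u)$, where $u$ witnesses thickness for $f^n\sigma\psi$. Some unit vector $D(\sigma\psi)(u)e$ is contracted by $Df^n$. Thickness forces $|e|<1/\zeta$, so $\|D(\sigma\psi)(u)\|>\zeta$. Hence $\|D(\sigma\psi)\|\ge\zeta/2$ on $B(u,\zeta/2)$, while $\|D(f^n\sigma\psi)\|\le1$.

It follows that at each point of $B_n^W(x,\zeta^2/4)\subset\sigma\psi(B(u,\zeta/2))$, some unit tangent vector is expanded by at most $2/\zeta$. Over these points,
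\[
\Jac(f^n\sigma)\le\frac2\zeta\,\big\|{\textstyle\bigwedge^{k-1}}D(f^n\sigma)\big\|\le\frac2\zeta\sum_{i=1}^k\Jac\big(f^n\sigma|_{\{u_i=\mathrm{const}\}}\big).
\]
Also $w_n$ varies by a bounded factor on this ball, because each $f^i\sigma\psi$ is $1$-Lipschitz and $n\zeta^\alpha$ is bounded.

Let $E\subset A$ be a maximal $\zeta^2/4$-separated set for $d_n^W$. The $\zeta^2/8$-balls around its points are disjoint, and their images under $f^n$ have volume at least $c\zeta^{3k}$. The area formula, Fubini's theorem, and \eqref{eq:lowvol} give
\[
Y_n(A)\le C\sum_{x\in E}w_n(x)\le C\zeta^{-3k-1}e^{-3\eta_0n}\le Ce^{-2\eta_0n}.
\]
So $Y_L(A)\le Ce^{-2\eta_0n+2\gamma n'}$. For large $n$, the two contributions add up to less than $e^{-\eta L}$.
\end{proof}

Call $j$ a \emph{poor time} for $x\in W$ if $\hat f^j\hat x\in\Gamma_n$, or if $f^jx$ is not $e^{-2bL}$-regular in $f^jW$.

\begin{lemma}\label{lem:poor}
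Let $\theta>0$. For large $s$ and $n\ge n(s)$ there are $C,\eta'>0$ such that, in any cell, the set of points with at least $\theta t$ poor times in $[0,t)$ has $Y_t\le Ce^{-\eta't}$.
\end{lemma}

\begin{proof}
Take $\gamma<\theta\eta/10$. By Lemmas \ref{lem:thin} and \ref{lem:critical}, in any cell the points for which $0$ is poor have $Y_L\le2e^{-\eta L}$. The whole cell has $Y_L\le e^{3\gamma L}$. Each point in question has at least $\theta t/L$ poor times in some residue class modulo $L$. Cut time into blocks that start in this class, and apply \eqref{eq:compose}. Summing over the classes and over the patterns of poor blocks gives $Y_t\le C\,4^{t/L}e^{(3\gamma-\theta\eta)t}$. This decays exponentially when $L$ is large.
\end{proof}

We also need the following observation. Let $\mu$ be an equilibrium state, not necessarily ergodic, and let $\hat\omega$ be any invariant lift of $\mu$ to $\hat M$. Planes transverse to $E^s$ approach $E^u$ under iteration. So by invariance, almost every plane $E\ne E^u$ meets $E^s$ nontrivially, and therefore
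\begin{equation}\label{eq:lift}
\hat\omega\{E\ne E^u\}\le\hat\omega(\Gamma_n)+\mu\{x:\|Df^n|_{E^s(x)}\|\ge1\}.
\end{equation}
The last term tends to zero as $n\to\infty$.

\subsection{Finiteness}

\begin{proof}[Proof of Theorem \ref{thm:smooth}(1)]
Only finiteness remains. Suppose that $\mu_i$ are distinct ergodic equilibrium states, and pass to a subsequence with $\hat\mu_i\to\hat\omega$. By upper semicontinuity, the projection $\mu$ of $\hat\omega$ is an equilibrium state.

Fix $\theta>0$, and take $s$ and $n$ as in Lemma \ref{lem:poor}. Then $\hat\mu_i(\Gamma_n)\le\theta$ for every $i$. Otherwise, some set of positive conditional measure in an unstable leaf would have exponentially small $Y_t$, contrary to Lemma \ref{lem:entropy}. Since $\Gamma_n$ is open, $\hat\omega(\Gamma_n)\le\theta$. Letting $n\to\infty$ and then $\theta\to0$ in \eqref{eq:lift} gives $\hat\omega=\hat\mu$.

Choose $\beta$ as in \eqref{eq:beta} with $\int\beta\,d\hat\mu<\eps/4$, and put $\ell=\ell_0$. Then $\hat\mu_i(\Pi)>0$ for all large $i$. Cover $\hat M$ by finitely many balls of diameter less than $\delta$. For one of them, the corresponding data are adapted to two different measures $\mu_i$. This contradicts Theorem \ref{thm:converse}(1).
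\end{proof}

\subsection{Uniform counting bounds}
Suppose now that the equilibrium state $\mu$ is unique. Choose $\beta$ with $(1+4/\eps)\int\beta\,d\hat\mu<\eps/8$. Take $\ell=\ell_0$, and let $r$ and $\delta$ be as in \S\ref{sec:counting}. Let $O$ be the closed $\delta/2$-neighborhood of the support of $\hat\mu|_\Pi$. By ergodicity, $O$ is $\delta$-linked. Add to $\beta$ a continuous function with values in $[0,1]$ that vanishes on this support and equals $1$ outside $O$. The sum $\beta'$ satisfies $\int\beta'\,d\hat\mu<\eps/8$.

Given $s$ and $\zeta$, define the \emph{cost} of time $j$ for $x\in W$ to be $\beta'(\hat f^j\hat x)$, plus $1$ if $f^jx$ is not $\zeta$-regular in $f^jW$.

\begin{lemma}\label{lem:cost}
There are $s$ and $\zeta,\eta_1,C>0$ such that, in any cell of class $s$, the set of points whose total cost on $[0,t)$ is at least $\eps t/2$ has $Y^1_t\le Ce^{-\eta_1t}$.
\end{lemma}

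\begin{proof}
Choose $\theta>0$ with $2\theta\|\beta'\|_\infty<\eps/8$. Take $s_1$ and $n$ as in Lemma \ref{lem:poor}, with $n$ so large that the last term of \eqref{eq:lift} is less than $\theta$. Consider the compact set of invariant measures $\hat\omega$ on $\hat M$ with $\hat\omega(\Gamma_n)\le\theta$ and $\int\beta'\,d\hat\omega\ge\eps/4$. By \eqref{eq:lift}, none of them projects to $\mu$. By uniqueness and upper semicontinuity, their projections $\omega$ satisfy $h_\omega(f)+\int\ph\,d\omega<P-3\gamma$ for some $\gamma>0$.

Let $A_t\subset M$ be the projection of the set of points of $\hat M$ that visit $\Gamma_n$ at most $\theta t$ times in $[0,t)$ and have $S_t\beta'\ge\eps t/4$. Apply the usual proof of the variational principle \cite[Theorem 9.10]{Wal} to separated subsets of $A_t$, keeping track of their lifts. It gives $\ZZ_t(A_t,\tau)\le C_\tau e^{-2\gamma t}$ for every $\tau>0$.

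Now choose $s\ge s_1$ large enough for \eqref{eq:yomdin} with this $\gamma$, and for Lemma \ref{lem:poor} with frequency $\eps/4$. Let $\zeta$ be the regularity threshold from this second use of the lemma. Each point in question satisfies one of three conditions: it lies in $A_t$, or it visits $\Gamma_n$ more than $\theta t$ times, or it fails to be $\zeta$-regular at least $\eps t/4$ times. Each of these three sets has exponentially small $Y_t^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}(2)]
Let $\sigma$ be a cell of class $s$ in $W$. We first show that $Y_n^1(\im\sigma)\le C$ for all $n$.

Given $x\in\im\sigma$, let $[0,j)$ be the longest initial subinterval of $[0,n)$ with average cost at least $\eps$; it may be empty. The points with $j=n$ are handled by Lemma \ref{lem:cost}. If $j<n$, let $(l,n)$ be the longest terminal subinterval of $[j,n)$ with average cost at least $\eps$. Then $j\le l<n$, and all initial and terminal subintervals of $[j,l]$ have average cost less than $\eps$. In particular, at times $j$ and $l$ the orbit is $\zeta$-regular and its lift lies in $O$. By \eqref{eq:beta}, the segment from $j$ to $l$ is good.

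Fix $j$ and $l$. We cover the corresponding points in three steps.

\emph{From $0$ to $j$.} Lemma \ref{lem:cost} gives a cover by cells of class $1$ in $f^jW$, with total weight at most $Ce^{-\eta_1j}$.

\emph{From $j$ to $l$.} Cut each of these cells into boundedly many sets of intrinsic diameter at most $q(\zeta)/2$. In each set, take a maximal family of our points whose images at time $l$ are $\min(\zeta^2/4,r)$-separated in $f^lW$. Its total weight for this step is bounded. This follows from Corollary \ref{cor:count} if $l-j$ is large, and is trivial otherwise. The balls of radius $\min(\zeta^2/4,r)$ around these points cover the set. By regularity, each of them lies in a cell of class $s$ at time $l$. The weights vary by a bounded factor on each ball, by Lemma \ref{lem:piece}(b).

\emph{From $l$ to $n$.} Either $n-l=1$, or the total cost on $[l,n)$ is at least $\eps(n-l)/2$. So Lemma \ref{lem:cost} covers our points in each of the new cells with total weight at most $Ce^{-\eta_1(n-l)}$.

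Composing these covers gives
\[
Y_n^1(\im\sigma)\le C+C\sum_{0\le j\le l<n}e^{-\eta_1j}e^{-\eta_1(n-l)}\le C.
\]
A cell of class $1$ has volume at most $1$, which gives the upper bound for the integral. It also contains boundedly many intrinsically $r$-separated points. So $\Sigma(\im\sigma)\le C$ for any fixed data, and \eqref{eq:m-sigma} gives $m_W(\im\sigma)\le C$ when the data are adapted. Finally, a compact subset of $W$ is covered by finitely many cells.

For the lower bound, apply \eqref{eq:transfer} with the interior of $A$ in the role of $W$. Replacing it by a fixed iterate only changes the constants. Choose $i_0$ with $\mu(\bigcup_{0\le i\le i_0}f^{-i}K)>1-\mu(K')/2$. Then for every large $n$ there is $t\in[n,n+i_0]$ with $\Sigma_t(\pi K')\ge c$. The balls $B_t^W(z,r/2)$ around $r$-separated points of $\pi K'\cap W_t$ are disjoint. By Lemma \ref{lem:piece}, their images under $f^t$ have volume at least $c$, and $w_t$ varies by a bounded factor on each of them. Hence $\int_Aw_t\Jac(f^t|_W)\,d\vol_W\ge c$. Passing from $t$ to $n$ changes the integrand by a bounded factor.
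\end{proof}

\end{document}
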